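\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\RG}{RG}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\let\phi\varphi

\title[Property (T) and rank gradient]{Residually finite groups with Property (T) can have positive rank gradient}
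\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct an infinite hyperbolic group with Property (T) and a chain of finite index normal subgroups, with trivial intersection, along which the rank grows linearly in the index. The associated profinite action is free and has cost greater than one. Thus the cost one theorem of Hutchcroft and Pete has no analogue for rank gradient.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{GJM}, Grabowski, Jard\'on-S\'anchez and Mellick proved that an aperiodic probability measure preserving (pmp) equivalence relation with Property (T) has an extension of cost one, generalising the theorem of Hutchcroft and Pete \cite{HP} on Kazhdan groups. Both arguments produce a new action. They leave open the cost of a given one, and in particular of the profinite actions, whose cost counts generators of finite index subgroups. In this paper we show that the cost one theorem fails for these actions.

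Write $d(\Gamma)$ for the minimal number of generators of $\Gamma$. A \emph{residual chain} is a decreasing sequence $(\Gamma_n)$ of finite index normal subgroups with trivial intersection. Its \emph{rank gradient}, introduced by Lackenby \cite{La}, is
\[
\RG(\Gamma,(\Gamma_n))=\lim_{n\to\infty}\frac{d(\Gamma_n)-1}{[\Gamma:\Gamma_n]}.
\]
Ab\'ert and Nikolov \cite{AN} proved that the action of $\Gamma$ on $\varprojlim\Gamma/\Gamma_n$ has cost $1+\RG(\Gamma,(\Gamma_n))$. The expectation that Property (T) forces the rank gradient to vanish goes back to their work, and Hutchcroft and Pete single out \cite[Conjecture 17]{AN} as a reason for asking whether Kazhdan groups have fixed price one. See \cite{Ab} for the history of rank gradient. Our main result is the following.

\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:intro}
There is an infinite torsion-free hyperbolic group with Property (T) which has a residual chain of positive rank gradient.
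\end{theorem}

\begin{corollary}[See Corollary \ref{cor:cost}]
There is a group with Property (T) which has a free ergodic profinite action of cost greater than one. In particular, the passage to an extension in the theorem of \cite{GJM} cannot be omitted.
\end{corollary}

In contrast, higher rank lattices have fixed price one, and so zero rank gradient, by work of Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}. A further criterion for fixed price one is due to Slutsky \cite{Sl}. The closest earlier result in our direction is the recent group without fixed price of \cite{OAI}. That group is an amalgam mapping onto $\mathbb Z$, and its expensive action is Bernoulli. The lower bound there is obtained from random permutation actions of a free group. We have no such supply of finite actions for a Kazhdan group, and need a criterion which can be checked for algebraic quotients.

The first ingredient of the proof is such a criterion, Theorem \ref{thm:rank}. It concerns graphical small cancellation complexes whose cells are cones over a fixed graph $L$. If small subgraphs of $L$ are nearly forests, and if the cells overlap in the pattern of a good enough expander, then the rank of the fundamental group is linear in the number of cells. The proof, in Section \ref{sec:rank}, builds on the shortening method of Arzhantseva and Ol'shanskii \cite{AO}, which is also used in \cite{OAI}, and on the completion procedure of McCammond and Wise \cite{MW2}. Placing a fixed random graph inside a spectral expander is an idea familiar from lossless expanders \cite{CRVW}.

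In Section \ref{sec:group} we construct the group. Its generators are the edges of a graph. Nearby generators commute, and those at a vertex satisfy the parity checks of a linear code. Property (T) follows from a noncommutative version of the distance bound for expander codes \cite{SS}, in the form of an inequality $\Delta^2\geq c\Delta$ as in \cite{Oz}. The graph is the intersection graph of random planes over a finite field. This geometry, together with the high rate of the code, gives many representations in characteristic $p$. Ershov \cite{Er} had shown earlier that Kazhdan groups can have a great deal of freedom in characteristic $p$.

The expansion which Property (T) provides is too weak for our criterion. In Section \ref{sec:chain} we construct a residual chain with much better expansion. Its quotients are groups of block triangular matrices, with diagonal blocks over fields of rapidly increasing size. The diagonal blocks are treated by the method of Bourgain and Gamburd \cite{BG}, with random specialisation as in \cite{BGGT}. For the unipotent part we use a differencing argument inspired by Lindenstrauss and Varj\'u \cite{LV}.

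Section \ref{sec:main} assembles the proof. The appendix contains the probabilistic construction of the graph.

\section{Preliminaries}

\subsection{Graphs and cone complexes}

For a finite graph $H$, we write $|H|$ for its number of \emph{edges} and $b_1(H)$ for its first Betti number. Cycles are embedded. A \emph{branch vertex} has degree at least $3$, and an \emph{arc} is a maximal path whose interior vertices have degree $2$. An \emph{immersion} is a locally injective map of graphs. Any map from a finite graph becomes an immersion after Stallings folds, and folds are surjective on fundamental groups.

We use Takahasi's theorem \cite{Ta}: in a free group, an ascending chain of subgroups of bounded rank stabilises.

\begin{definition}
Let $M\geq3$. Let $L$ be a finite connected graph with all degrees at least $2$, in which no two vertices of degree $2$ are adjacent. Let $\cG$ be a finite connected simple graph with degrees at most $M$, covered by subgraphs $L_1,\dots,L_n$ isomorphic to $L$. Suppose that each vertex lies in at most $M$ of the $L_i$, and that for $i\neq j$ every non-backtracking path in $L_i\cap L_j$ has length at most $4$. The space $X$ obtained by attaching to $\cG$ a cone over each $L_i$ is an \emph{$(L,M)$-complex with $n$ cones}.
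\end{definition}

If $L$ has girth greater than $24$, then the $L_i$, labelled by the edges of $\cG$, satisfy the graphical $C(7)$ condition. Identifying all vertices of $\cG$ changes $X$ only by a wedge of circles, up to homotopy. Graphical small cancellation theory therefore gives the following.

\begin{theorem}[{\cite[Section 2]{Gr}, \cite[Theorem 9.4]{MW1}}]\label{thm:sc}
Let $X$ be an $(L,M)$-complex, where $L$ has girth greater than $24$. Then $X$ is aspherical and $\pi_1X$ is torsion-free and hyperbolic. Every null-homotopic loop in $\cG$ bounds a disc diagram whose faces map to cycles of the $L_i$ and whose interior arcs have length at most $4$. Unless it is a point, such a diagram has a spur, or a face whose boundary consists of a subpath of the loop and at most three interior arcs.
\end{theorem}

\subsection{Averaging operators}

Let $\mu$ be a finitely supported symmetric probability measure on a group $\Gamma$. We denote by $T$ its averaging operator in any unitary representation. For a subset $\Omega$ of a $\Gamma$-set, let $\|\Omega\|$ be the norm of the compression of $T$ to $\ell^2(\Omega)$.

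\begin{lemma}\label{lem:norm}
\begin{enumerate}[(a)]
\item If $\pi$ is a map of $\Gamma$-sets, then $\|\Omega\|\leq\|\pi(\Omega)\|$.
\item Suppose some steps of the $\mu$-walk are called \emph{ascending}, and that the reverse of an ascending step is never ascending. If a step from each point of $\Omega$ ascends with probability at least $1-\eps$, then $\|\Omega\|\leq2\sqrt\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), replace a function by its $\ell^2$-norms on the fibres of $\pi$. For (b), let $B$ be the matrix of non-ascending steps in $\Omega$. The compression of $T$ is at most $B+B^t$ entrywise. The row sums of $B$ are at most $\eps$ and its column sums are at most $1$, so $\|B\|\leq\sqrt\eps$.
\end{proof}

\subsection{Expansion in special linear groups}

Fix $K\geq3$ and a prime $p>K$. Let $q$ be a large power of $p$ and $S=\SL_K(\FF_q)$. Every nontrivial irreducible representation of $S$, or of the stabiliser in $S$ of a nonzero vector, has dimension at least $(q-1)/2$, see \cite{LS}. We need two more standard facts.

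\begin{lemma}\label{lem:LP}
If $H<S$ is proper, then either $\Ad H$ is reducible on $\fsl_K(\overline\FF_p)$, or $\tr\Ad h$ lies in a proper subfield of $\FF_q$ for every $h\in H$.
\end{lemma}

\begin{proof}
By \cite[Theorem 0.5]{LP} there are three possibilities. If $H$ lies in a proper algebraic subgroup of positive dimension, it preserves the Lie algebra of that subgroup. If $H$ has bounded order, its traces have bounded degree over $\FF_p$. Otherwise the image of $H$ in $\mathrm{PGL}_K$ lies between a conjugate of $\mathrm{PGL}_K(q_0)$ or $\mathrm{PGU}_K(q_0)$ and its derived subgroup. Then the traces lie in $\FF_{q_0}$, and $q_0<q$ because $S$ has no proper subgroup of bounded index.
\end{proof}

\begin{theorem}[Bourgain--Gamburd flattening]\label{thm:BG}
For every $a>0$ there is $j_0$ such that the following holds for large $q$. If $\nu$ is a symmetric probability measure on $S$ giving mass at most $q^{-a}$ to every coset of a proper subgroup, then $\sum_{h\in S}\nu^{*j_0}(h)^2\leq q^{1/2}/|S|$.
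\end{theorem}

This is the iteration of \cite{BG}, which combines the weighted Balog--Szemer\'edi--Gowers lemma \cite[Section 1.4]{Tao} with the product theorem of \cite{BGT,PS}.

\section{A lower bound on the rank}\label{sec:rank}

In this section we prove the criterion for linear growth of rank.

\begin{definition}
A finite graph $L$ is \emph{$(\eta,\sigma)$-thin} if $b_1(H)\leq\eta|H|$ for every subgraph $H$ with $|H|\leq\sigma|L|$. An $(L,M)$-complex with $n$ cones is \emph{$(\theta,\delta)$-expanding} if for every set $I$ of at most $\delta n$ indices,
\[
\sum_{i\in I}\#\{\text{vertices of $L_i$ lying in $L_j$ for some $j\in I\setminus\{i\}$}\}\leq\theta|L||I|.
\]
\end{definition}

\begin{theorem}\label{thm:rank}
For every $M$ there is $\eta>0$ such that for every $\sigma\in(0,1)$ there are $\theta>0$ and $g_0$ with the following property. Let $L$ be $(\eta,\sigma)$-thin of girth at least $g_0$, and let $\delta>0$. Then there is $C$ such that every $(\theta,\delta)$-expanding $(L,M)$-complex $X$ with $n$ cones and $\chi(X)\geq n$ satisfies
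\[
n\leq C\,(d(\pi_1X)+1).
\]
\end{theorem}

Here is the idea. We represent a generating set by a graph immersed in $\cG$, and repeatedly complete relators which it nearly contains. While the graph has small complexity, thinness and expansion show that its complexity is in fact bounded linearly in the number of generators. So the process stops early. When it stops, the coned-off graph has the same fundamental group as $X$, and it must then carry all of $H_2(X)$.

We first choose the constants. Put $C_0=4M^{310}$, $\eta=1/(8C_0)$ and $w=\lfloor\sigma|L|/(4C_0)\rfloor$. Since $|L|\geq g_0$, we may assume that $|L|$ is large in terms of $M$ and $\sigma$. There is $w'=c|L|\leq w/2$, with $c=c(M,\sigma)>0$, such that
\begin{equation}\label{eq:steiner}
\parbox{0.82\textwidth}{the $4$-neighbourhood of any set of fewer than $w'$ vertices of $L$ lies in a connected subgraph with fewer than $w/(8M)$ vertices.}
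\end{equation}
Indeed, if $g_0>2R+1$ then a maximal set of vertices at mutual distance greater than $2R$ has at most $2^{1-R/2}|L|$ elements. Joining them by paths of length at most $4R+1$ gives a connected subgraph with at most $(4R+2)2^{1-R/2}|L|$ vertices. Attaching the $4$-neighbourhood of a vertex to it costs at most $2R+M^5$ more. Take $R$ large and then $c$ small. Finally, choose $\theta=\theta(M,\sigma)$ so that
\begin{equation}\label{eq:theta}
(M^2+1)\theta|L|+2\leq w'/(2M).
\end{equation}

Let $r=d(\pi_1X)$. We may assume that $r\leq\delta n$ and $n\geq2$. As $X$ is aspherical and $\chi(X)\geq2$, the group $\pi_1X$ is nontrivial.

\subsection{Models}

A graph is \emph{tight} relative to a set $P$ if its vertices of degree at most $1$ lie in $P$, and each of its vertices is within distance $12$ of a vertex in $P$ or a branch vertex. Tightness is preserved by unions and by images under immersions.

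\begin{lemma}\label{lem:tight}
Let $P$ be a set of fewer than $w$ vertices of $L$. Any union of subgraphs of $L$, each tight relative to $P$ and with at most $\sigma|L|$ edges, has at most $100w$ edges.
\end{lemma}

\begin{proof}
Cut one such subgraph $H$ at $P$ and at its branch vertices. This gives at most $3(b_1(H)+w)$ segments, each of length at most $25$. Hence $|H|\leq75(\eta|H|+w)$, and so $|H|\leq100w$. The union of two such subgraphs is tight and has at most $200w\leq\sigma|L|$ edges, so the lemma follows by induction.
\end{proof}

Let $Y\to\cG$ be an immersion of a finite connected graph. A \emph{sheet} over $L_i$ is a component $Z$ of the preimage of $L_i$. We write $\bar Z\subseteq L_i$ for its image. The sheet is \emph{large} if $|\bar Z|>\sigma|L|$, and \emph{full} if it maps isomorphically onto $L_i$. A \emph{contact vertex} of $Z$ is a vertex of $Z$ incident to an edge of $Y$ which does not lie over $L_i$. Let $Y^*$ be $Y$ with a cone attached over each sheet. It maps to $X$.

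\begin{definition}
A \emph{model} is such an immersion, with a set $P$ of \emph{marked} vertices and a set of full sheets called \emph{declared}, satisfying the following.
\begin{enumerate}[(M1)]
\item $Y$ is tight relative to $P$.
\item $\pi_1Y^*$ can be generated by $r$ elements, and it maps onto $\pi_1X$.
\item The \emph{size} $\rho+wf$ is at most $\delta n$. Here $f$ is the number of declared sheets, and $\rho$ is the first Betti number of the space $Y^\circ$ obtained by coning off only the declared sheets.
\end{enumerate}
\end{definition}

Models exist: fold a bouquet of $r$ generating loops, mark every vertex and declare nothing.

A vertex of a sheet $Z$ is \emph{special} if it is marked or is a contact vertex. By (M1), $Z$ is tight relative to its special vertices. Let $P(Z)\subseteq\bar Z$ be their image. The \emph{deficit} of $Z$ is $\max(0,w-|P(Z)|)$ if $Z$ is large, and $0$ otherwise. The \emph{potential} of the model is the non-negative integer
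\[
\Phi=2M\big(|P|+\#\{\text{leaves of }Y\}\big)+\sum_Z\text{deficit}(Z).
\]
A model is \emph{minimal} if it has the least possible potential.

\subsection{Enlarging and shrinking models}

Let $Z$ be a sheet over $L_i$. Let $C\subseteq L_i$ be one of the following:
\begin{enumerate}[(i)]
\item the empty graph, or a cycle with at most $12$ edges outside $\bar Z$;
\item all of $L_i$, provided that $Z$ is large.
\end{enumerate}
Put $Z^+=\bar Z\cup C$. The corresponding \emph{enlargement} $Y'$ is obtained by gluing $Y$ to $Z^+$ along the map $Z\to Z^+$, and then folding. The images of marked vertices are marked, and the images of declared sheets are declared. In case (ii) we also declare $Z^+$.

\begin{lemma}\label{lem:enlarge}
An enlargement satisfies (M1) and (M2), and does not increase $\Phi$. In case (i) the size increases by at most $|L|$. In case (ii) it increases by at most $w-e(Z)$, where $e(Z)$ is the dimension of the image of $H_1(Z;\mathbb Q)$ in $H_1(Y^\circ;\mathbb Q)$.
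\end{lemma}

\begin{proof}
The group $\pi_1Y'$ is generated by the image of $\pi_1Y$ and by loops in $Z^+$. This gives (M2) and the bounds on the size. The map $Y\to Y'$ is an immersion, so it sends branch vertices to branch vertices. It also sends special vertices of sheets to special vertices. No new vertex is a leaf. In case (i), a new vertex is within distance $6$ of an old vertex which has gained an edge, and the latter is marked or has become a branch vertex. In case (ii), each new vertex is within distance $1$ of a branch vertex. This proves (M1). Neither $|P|$ nor the number of leaves increases.

Let $Z'$ be a sheet of $Y'$ over $L_j$ with positive deficit. We claim that it contains the image of a large sheet of $Y$. That sheet has at least the same deficit, so the claim finishes the proof.

Suppose the claim fails. Then $\bar Z'$ is a union of subgraphs of three kinds. The first are images of sheets of $Y$ which are not large. The second, for $j\neq i$, are components of $C\cap L_j$. These are trees of diameter at most $4$, whose vertices of degree at most $1$ are contact vertices. The third, for $j=i$ and in case (i), is $Z^+$, which has at most $100w+12$ edges by Lemma \ref{lem:tight}. All of them are tight relative to $P(Z')$ and have at most $\sigma|L|$ edges. By Lemma \ref{lem:tight}, $Z'$ is not large, a contradiction.
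\end{proof}

\begin{lemma}\label{lem:minimal}
In a minimal model,
\begin{enumerate}[(a)]
\item $Y$ has no leaves;
\item every arc of $Y$ lying on a cycle of a sheet has length at most $300$;
\item every declared sheet has at least $w'$ contact vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
If one of the statements fails, we pass to a subgraph of smaller potential without changing $\pi_1Y^*$ or increasing the size. Since $\pi_1X\neq1$, the graph $Y$ is neither a path nor a cycle of a sheet.

(a) Delete the arc from a leaf to a branch vertex $y$, keeping $y$ and marking it. This removes one leaf and $j\geq1$ marks. Each of the at most $M$ sheets through $y$ loses at most $j$ special vertices, since a sheet with a contact vertex on the deleted part does not contain the leaf. So $\Phi$ changes by at most $-2M(j+1)+2M+Mj<0$.

(b) Delete the interior of a longer arc and mark its ends. Only one sheet contains the whole arc. It is not declared, and it stays connected. The other sheets meet the arc in paths of length at most $4$, which lie on none of their cycles. So $\pi_1Y^*$ is unchanged. By (M1) we remove at least $11$ marks, and each removal lowers $\Phi$ by at least $2M-M$. We add at most two marks and one leaf, and the surviving sheets lose at most $2M$ contact vertices in total. So $\Phi$ changes by at most $-11M+6M+2M<0$.

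(c) Let $Z$ be declared, with fewer than $w'$ contact vertices. Its marks and its deficit together contribute at least $w-w'\geq w/2$ to $\Phi$. Replace $Z$ by the connected subgraph $Z^-$ which \eqref{eq:steiner} provides for its contact vertices. Mark all vertices of $Z^-$, and do not declare it. The new marks and leaves contribute less than $w/2$, and $Z^-$ is not large.

A sheet not contained in $Z$ meets $Z$ in trees of diameter at most $4$, each containing a contact vertex of $Z$. It is therefore unchanged and keeps its special vertices. The other sheets contained in $Z$ are not large. Hence $\Phi$ decreases and $\pi_1Y^*$ is unchanged. Finally, $f$ drops by one, while $\rho$ increases by at most $b_1(Z^-)\leq w$.
\end{proof}

\subsection{Counting cycles}

The next lemma is where expansion is used. For a sheet $Z$, let $Z^c$ be the union of its cycles.

\begin{lemma}\label{lem:count}
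In a minimal model, $w'f\leq4M\rho$ and $\sum_{Z\text{ undeclared}}|Z^c|\leq C_0\rho$.
\end{lemma}

\begin{proof}
Let $O$ be the set of vertices lying in two or more declared sheets, and let $m_i$ be the number of declared sheets over $L_i$. Charge each vertex of $O$ to a declared sheet through it for which $m_i$ is least. Applying expansion to the sets $\{i:m_i\geq t\}$, which have size at most $f\leq\delta n$, and summing over $t\geq1$, we obtain $|O|\leq\theta|L|f$.

Let $B$ consist of the contact vertices of declared sheets and the branch vertices lying in no declared sheet. By Lemma \ref{lem:minimal}(c), $|B|\geq w'f/M$. We have
\[
2\rho\geq-2\chi(Y^\circ)=-2f+\sum_{y}\Big(\deg_Yy-2-\sum_{Z\ni y\text{ declared}}(\deg_Zy-2)\Big).
\]
The summand is $0$ outside $B$, at least $1$ on $B\setminus O$, and at least $-M^2$ on $O$. By \eqref{eq:theta} we get $2\rho\geq|B|-w'f/(2M)\geq|B|/2$. This proves the first inequality.

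By Lemma \ref{lem:minimal}(b), each edge on a cycle of an undeclared sheet is within distance $300$ of a branch vertex of $Y$ on that cycle. If this vertex lies in a declared sheet, the cycle leaves that sheet within $4$ steps, at a contact vertex. So the edge is within distance $304$ of $B$. Degrees are at most $M$ and each edge lies in at most $M$ sheets. The sum in the statement is therefore at most $M^{310}|B|\leq C_0\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Start from a minimal model, and apply enlargements which change it and satisfy (M3) for as long as possible. All models obtained are minimal, so they have no leaves. Hence each step either strictly increases the subgroup $\pi_1Y\leq\pi_1\cG$, or keeps $Y$ and declares another sheet. Since $b_1(Y)\leq\rho+f|L|$ is bounded, Takahasi's theorem shows that the process stops. Consider the final model.

We claim that $\rho\leq4r$. Let $Z$ be a sheet such that the image of $Z^c$ has at most $\sigma|L|$ edges. For each $t\geq1$, the vertices and edges with at least $t$ preimages in $Z^c$ form a subgraph of this image. Applying thinness and summing over $t$ gives $-\chi(Z^c)\leq\eta|Z^c|$. By thinness again, every component of $Z^c$ has at least $1/\eta$ edges. Thus $b_1(Z)\leq2\eta|Z^c|$.

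By Lemma \ref{lem:count}, the undeclared sheets of this kind have total first Betti number at most $\rho/4$. The remaining undeclared sheets are large, and there are at most $C_0\rho/(\sigma|L|)$ of them. Since $b_1(Y^*)\leq r$, the sum of $e(Z)$ over all undeclared sheets is at least $\rho-r$. If $\rho>4r$, some large undeclared sheet therefore has $e(Z)>\sigma|L|/(2C_0)>w$. An enlargement of type (ii) then decreases the size, contrary to the choice of the model. This proves the claim.

By Lemma \ref{lem:count}, the size is at most $C_1r$, where $C_1$ does not depend on $X$. If $C_1r+|L|>\delta n$ we are done. Otherwise every enlargement of type (i) satisfies (M3), and so leaves the model unchanged. This means that each sheet embeds in its $L_i$, and contains every cycle of which it misses at most $12$ edges.

It follows that $\pi_1Y^*\to\pi_1X$ is injective. Indeed, take a loop in $Y$ bounding a diagram as in Theorem \ref{thm:sc}. A spur can be removed because $Y$ is immersed. The boundary of a face with at most three interior arcs lifts to a sheet, so we can push the loop across this face inside $Y^*$. By induction the loop is trivial in $Y^*$.

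Thus $Y^*\to X$ is an isomorphism on $\pi_1$. As $X$ is aspherical, Hopf's theorem shows that it is onto on $H_2$. Therefore
\[
n-1\leq b_2(X)\leq b_2(Y^*)\leq\sum_Zb_1(Z)\leq f|L|+C_0\rho\leq(C_1|L|+4C_0)\,r.\qedhere
\]
\end{proof}

\section{Kazhdan groups from expander codes}\label{sec:group}

We now construct a group with Property (T) to which Theorem \ref{thm:rank} applies, together with enough representations to separate its elements.

\subsection{Configurations of planes}

Let $D$ be a large multiple of $20$, and put
\[
s=D/20,\qquad\kappa=5D^2,\qquad\ell=10\kappa,\qquad K=\ell(\ell+1)/2.
\]
Let $p>K$ be a prime, $Q$ a power of $p$, $k=\FF_Q$ and $V=\Sym^2(k^\ell)\cong k^K$.

A \emph{plane} is a $3$-dimensional subspace of $k^\ell$. A finite family of planes $(P_x)$ has an intersection graph $\Theta$, in which $x\neq y$ are adjacent if $P_x\cap P_y\neq0$. In our families this intersection is spanned by one vector $z_f$, where $f=xy$. We put $\alpha_f=z_f^2\in V$.

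We identify an edge with its pair of endpoints. For a set $B$ of vertices, let $N(B)$ consist of $B$ and its neighbours, and put
\[
P_B=\sum_{x\in B}P_x,\qquad V_B=\sum_{x\in B}\Sym^2P_x,\qquad T_f=V_{N(f)},\qquad W_f=V_{N(N(f))}.
\]
Let $E(x)$ be the set of edges at $x$, and let $E(e)=E(x)\cup E(y)$ for $e=xy$. Two edges are \emph{near} if they lie in a common $E(e)$. When the girth is large, any set of pairwise near edges lies in a single $E(e)$.

A system of \emph{checks} is a choice of vectors $c_{x,f}=(c^1_{x,f},\dots,c^s_{x,f})\in\FF_p^s$ for all $x$ and $f\in E(x)$. Given checks, an edge $e$ and $g\in\FF_p^{E(e)}$, define
\[
C_e=\Big\{w\in k^{E(e)}:\sum_{f\in E(x)}w_f\,c_{x,f}\otimes\alpha_f=0\text{ for both }x\in e\Big\},\qquad
U_g=\Big\{\sum_fg_fw_f\alpha_f:w\in C_e\Big\}.
\]

\begin{proposition}\label{prop:planes}
Let $D$ be large enough. For every $p$ and $\eta>0$ there is $\sigma>0$ such that, as $Q\to\infty$, there are families of planes with connected intersection graph $\Theta$ satisfying the following.
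\begin{enumerate}[(P1)]
\item All degrees lie in $[0.9D,1.1D]$. The adjacency matrix satisfies $\mathbf A\leq s\mathbf I+\mathbf J$ as a quadratic form, where $\mathbf J$ is the all-ones matrix.
\item $\Theta$ is $(\eta,\sigma)$-thin and its girth tends to infinity.
\item If $B$ is a subtree with $j\leq\kappa$ vertices, then $\dim P_B=2j+1$, and $\dim(P_B\cap P_e)\leq1$ for every edge $e$ disjoint from $B$.
\item Any $6$ of the points $z_f$, $f\in E(x)$, impose independent conditions on quadratic forms on $P_x$, and any $15$ impose independent conditions on quartic forms.
\item All but a proportion $o(1)$ of the $K$-tuples of edges $(e_i)$ are \emph{generic}. This means that $W_{e_i}\cap W_{e_j}=0$ for $i\neq j$, and that for any checks and any $g_i\in\FF_p^{E(e_i)}$ with all $U_{g_i}\neq0$, there is a basis $(u_i)$ of $V$ with $u_i\in U_{g_i}$.
\end{enumerate}
\end{proposition}

The proof is in the appendix. We fix such a $D$ and take $Q$ large. The reason for passing to symmetric squares is part (b) of the next lemma, which says that distant edges have no accidental linear dependence.

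\begin{lemma}\label{lem:position}
\begin{enumerate}[(a)]
\item If $B,B'$ are subtrees with a common vertex, whose union is a subtree with at most $\kappa$ vertices, then $V_B\cap V_{B'}=V_{B\cap B'}$.
\item Let $B$ be a subtree with at most $\kappa$ vertices and $e$ an edge disjoint from it. Then $V_B\cap V_e=k\alpha_f$ if an edge $f$ joins $e$ to $B$, and $V_B\cap V_e=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding one leaf at a time and using (P3), we see that $\dim V_B=5j+1$ if $B$ has $j\leq\kappa$ vertices. This gives (a). The same induction shows that if $z^2\in V_B$, then $z$ lies in one of the planes of $B$. Indeed, if a leaf $x$ is attached to $B_0$ by $f$, then elements of $V_B$ have no component in $(P_{B_0}/z_f)\otimes(P_x/z_f)$, so $z\in P_x$ or $z\in P_{B_0}$.

In (b), the intersection lies in $\Sym^2(P_B\cap P_e)$, which is zero or is spanned by a square $z^2$. If $z^2\in V_B\cap V_e$, then $z$ lies in a plane of $B$ and in a plane of $e$, so these planes are adjacent.
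\end{proof}

\subsection{Choice of the code}

A \emph{solution} is a family $v=(v_f)$ of functionals $v_f\in T_f^\perp\subseteq V^*$, indexed by the edges, such that at every vertex $x$
\begin{equation}\label{eq:solution}
\sum_{f\in E(x)}c_{x,f}\otimes\alpha_f\otimes v_f=0.
\end{equation}
Let $\cV$ be the $k$-vector space of solutions. Let $\cV_e$ be the space of \emph{local solutions}, which are indexed by $E(e)$ and satisfy \eqref{eq:solution} at the two ends of $e$. Partition the edges into \emph{classes}, whose number is bounded in terms of $D$, so that distinct edges in a class are at distance at least $5$.

\begin{lemma}\label{lem:checks}
If $p$ is large in terms of $D$ alone, the checks can be chosen so that:
\begin{enumerate}[(C1)]
\item at each $x$, any $s$ of the vectors $c_{x,f}$ are independent;
\item at each $x$, the tensors $c_{x,f}\otimes z_f^4$ span $k^s\otimes\Sym^4P_x$, even if two of them are omitted;
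\item for each class $\mathcal K$, the restriction map $\cV\to\bigoplus_{e\in\mathcal K}\cV_e$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard the $c^i_{x,f}$ as variables. We show that each condition is guaranteed by the non-vanishing of certain nonzero polynomials over $k$. For (C1) this is clear. For (C2), give each standard basis vector of $k^s$ to $15$ of the remaining edges, and use (P4) and $15s+2\leq0.9D$.

For (C3), call the ends of each $e\in\mathcal K$ and the edges in $E(e)$ \emph{frozen}. It suffices that \eqref{eq:solution} define a surjection
\[
\bigoplus_{f\text{ unfrozen}}T_f^\perp\longrightarrow\bigoplus_{x\text{ unfrozen}}k^s\otimes V_x\otimes V_{N(x)}^\perp.
\]
Orient $\Theta$ so that each $x$ has at least $\lfloor\deg x/2\rfloor$ outgoing edges. An unfrozen vertex meets at most one frozen edge, so it has $7s$ unfrozen outgoing edges. At each such vertex, give each standard basis vector to $7$ of these edges, and put $c_{x,f}=0$ on the other edges. The map is then block diagonal, and we need $\sum\alpha_f\otimes T_f^\perp=V_x\otimes V_{N(x)}^\perp$ for any $7$ edges at $x$.

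Dually, let $\phi\colon V_x\to V/V_{N(x)}$ be linear with $\phi(\alpha_f)\in T_f/V_{N(x)}$ for these edges. The seven subspaces are independent by Lemma \ref{lem:position}(a). By (P4), the seven $\alpha_f$ span $V_x$ and satisfy a relation with all coefficients nonzero. So $\phi=0$. Hence some maximal minor is a nonzero polynomial. It has degree at most $K$ in each variable, since $c^i_{x,f}$ occurs in at most $K$ columns.

Each variable occurs in boundedly many of our polynomials. Their product thus has degree less than $p$ in each variable, and so is nonzero at some $\FF_p$-point.
\end{proof}

We fix such a prime $p$ and such checks.

\subsection{The group and its representations}

\begin{definition}
Let $\Gamma$ be the group with a generator $a_f$ for each edge of $\Theta$, and relations
\[
a_f^p=1,\qquad[a_f,a_{f'}]=1\ \ (f,f'\text{ near}),\qquad\prod_{f\in E(x)}a_f^{c^i_{x,f}}=1\ \ (\text{all }x\text{ and }i\leq s).
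\]
\end{definition}

For a set $I$ of edges, let $A_I=\langle a_f:f\in I\rangle$. We abbreviate $A_{E(x)}$ to $A_x$ and $A_{E(e)}$ to $A_e$. A vector $g\in\FF_p^{E(e)}$ represents an element of $A_e$. The \emph{check vectors} $(c^i_{x,f})_{f}$, for $x\in e$, represent the identity.

\begin{proposition}\label{prop:T}
$\Gamma$ has Property (T).
\end{proposition}

\begin{proof}
In a unitary representation, let $1-\Pi_x$ and $1-\Pi_f$ be the projections onto the vectors fixed by $A_x$ and by $a_f$ respectively. By (C1), a nontrivial character of $A_x$ is nontrivial on at least $s+1$ generators, so $\sum_{f\in E(x)}\Pi_f\geq(s+1)\Pi_x$. For $f=xy$, the projections $\Pi_x$ and $\Pi_y$ commute and dominate $\Pi_f$, so $\Pi_x\Pi_y\geq\Pi_f$. With $\Delta=\sum_x\Pi_x$, property (P1) gives
\[
(s+1)\Delta\leq\sum_{x,y}\mathbf A_{xy}\Pi_x\Pi_y\leq s\Delta+\Delta^2.
\]
So $\Delta$ has no spectrum in $(0,1)$. Its kernel is the space of invariant vectors.
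\end{proof}

Endomorphisms of $V$ act on the right, and $\phi\otimes u$ denotes the map $u'\mapsto\phi(u')u$. For $v\in\cV$ and $g\in\FF_p^{E(e)}$, let
\[
N_g(v)=\sum_{f\in E(e)}g_f\,v_f\otimes\alpha_f.
\]
By \eqref{eq:solution}, this vanishes when $g$ is a check vector. If $f$ and $f'$ are near then $\alpha_f\in T_{f'}$, so $N_g(v)N_{g'}(v')=0$ for all $g,g'\in\FF_p^{E(e)}$ and $v,v'\in\cV$. Hence any solutions $v_i,v_i'$ over an extension field $F$ of $k$ define a representation $\rho_n$ of $\Gamma$ on $(V\otimes F)^n$, in which $g\in A_e$ acts by
\begin{equation}\label{eq:rho}
u_i\longmapsto u_i+u_iN_g(v_i)+u_{i-1}N_g(v'_i)\qquad(1\leq i\leq n,\ u_0=0).
\end{equation}

The next lemma will show that a product of the maps $N_g(v)$ vanishes identically only when the relations of $\Gamma$ force it to. Call $I\subseteq E(e)$ \emph{standard} if it is empty, a single edge, $E(x)$ for some $x\in e$, or $E(e)$. Let $\langle\alpha_I\rangle$ be the span of the $\alpha_f$ with $f\in I$. By Lemma \ref{lem:position}, $\langle\alpha_I\rangle\cap\langle\alpha_J\rangle=\langle\alpha_{I\cap J}\rangle$ for standard $I$ and $J$. Moreover, for any edge $f'$ the set $I$ of edges in $E(e)$ near $f'$ is standard, and
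\begin{equation}\label{eq:near}
V_e\cap T_{f'}=\langle\alpha_I\rangle.
\end{equation}

\begin{lemma}\label{lem:local}
Let $g\in\FF_p^{E(e)}$ and let $J\subseteq E(e)$ be standard.
\begin{enumerate}[(a)]
\item Let $I$ be standard, and suppose $\sum g_fw_f\alpha_f\in\langle\alpha_J\rangle$ for all $w\in C_e$ vanishing on $I$. Then, modulo check vectors, $g$ is supported on $I\cup J$.
\item Let $U$ be a subspace of $V_{e_0}$ for some edge $e_0$, and let $I=\{f\in E(e):U\subseteq T_f\}$. If $UN_g(v)\subseteq\langle\alpha_J\rangle$ for all $v\in\cV$, then $g$ represents an element of $A_IA_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to argue over $k$. Let $x\in e$ be such that neither $I$ nor $J$ contains $E(x)$, so that each meets $E(x)$ in at most one edge. Put $E'=E(x)\setminus(I\cup\{e\})$. Let $\phi$ be a quadratic form on $P_x$ vanishing at $z_f$ for $f\in J\cap E(x)$. It extends to a functional on $V$ which kills $\langle\alpha_J\rangle$. Applying the hypothesis to those $w$ supported on $E'$, we find quadratic forms $\phi_1,\dots,\phi_s$ with
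\[
g_f\,\phi(z_f)=\sum_ic^i_{x,f}\,\phi_i(z_f)\qquad(f\in E').
\]
If $\phi'$ is another such form, then $\sum_ic^i_{x,f}(\phi_i\phi'-\phi_i'\phi)(z_f)=0$ on $E'$. By (C2), $\phi_i\phi'=\phi'_i\phi$. Two of our forms are coprime, so there are constants $\lambda_i$ with $\phi_i=\lambda_i\phi$ for every $\phi$. Thus $g_f=\sum_i\lambda_ic^i_{x,f}$ on $E'\setminus J$.

Check vectors and vectors supported on $I\cup J$ satisfy the hypothesis. Subtracting them, we may assume that $g$ is supported on $\{e\}$ and that $e\notin I\cup J$. By (C2), the tensors $c_{x,f}\otimes\alpha_f$ with $f\in E'$ span $k^s\otimes V_x$, at both ends of $e$. So some $w\in C_e$ vanishing on $I$ has $w_e\neq0$. Since $\alpha_e\notin\langle\alpha_J\rangle$, we get $g=0$.

(b) By Lemma \ref{lem:position}, $V_{e_0}\cap W_e\subseteq T_{f_0}$ for some $x\in e$ and $f_0\in E(x)\setminus\{e\}$. If $U\subseteq V_e$ then $I=E(e)$ and there is nothing to prove. Otherwise, consider the first of the spaces $T_{f_0}\supseteq V_{N(x)}\supseteq V_e$ which does not contain $U$, and pick $u\in U$ outside it. In the three cases let $I_0$ be $\varnothing$, $\{f_0\}$ and $E(x)$ respectively. Then $I_0\subseteq I$, and Lemma \ref{lem:position}(a) shows that $u\notin\sum_{f\in E(e)\setminus I_0}T_f$.

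Choose $\phi\in V^*$ killing this sum, with $\phi(u)=1$. If $w\in C_e$ vanishes on $I_0$, then $(w_f\phi)_f$ is a local solution. By (C3) it extends to some $v\in\cV$, and $uN_g(v)=\sum g_fw_f\alpha_f$. Now apply (a).
\end{proof}

Taking $I=J=\varnothing$ in (a), we see that $U_g\neq0$ unless $g$ is a combination of check vectors. The local solutions $(w_f\phi)_f$ show that
\begin{equation}\label{eq:rankone}
\phi\otimes u\in N_g(\cV)\qquad\text{for all }\phi\in W_e^\perp\text{ and }u\in U_g.
\end{equation}
In particular, $A_e$ is exactly $\FF_p^{E(e)}$ modulo the check vectors.

Let $|\gamma|$ denote word length in $\Gamma$ with respect to $\bigcup_eA_e$.

\begin{proposition}\label{prop:faithful}
If $\gamma=g_1\cdots g_m$ with $g_j\in A_{e_j}$ and $m=|\gamma|\geq1$, then the multilinear map $(v_1,\dots,v_m)\mapsto N_{g_1}(v_1)\cdots N_{g_m}(v_m)$ on $\cV^m$ is nonzero.
\end{proposition}

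\begin{proof}
Let $U^0=V_{e_0}$, where $e_0$ is far from $e_1$. Let $U^j\subseteq V_{e_j}$ be the span of the spaces $U^{j-1}N_{g_j}(v)$ with $v\in\cV$. For $j<m$, put $I_j=\{f\in E(e_{j+1}):U^j\subseteq T_f\}$. We claim that
\[
|g_1\cdots g_jh|\leq j\qquad\text{for all }h\in A_{I_j}.
\]
This is clear if $I_j$ is empty, as it is for $j=0$. Otherwise let $J$ be the set of edges in $E(e_j)$ which are near every edge of $I_j$. By \eqref{eq:near}, $U^j\subseteq\langle\alpha_J\rangle$. By Lemma \ref{lem:local}(b), $g_j=g'g''$ with $g'\in A_{I_{j-1}}$ and $g''\in A_J$. The edges of $J\cup I_j$ are pairwise near, so $|g''h|\leq1$. By induction $|g_1\cdots g_{j-1}g'|\leq j-1$, and the claim follows.

If $U^m=0$, then Lemma \ref{lem:local}(b) gives $g_m\in A_{I_{m-1}}$. The claim then gives $|\gamma|\leq m-1$, a contradiction.
\end{proof}

\subsection{The associated cone complexes}

Let $L$ be the barycentric subdivision of $\Theta$, and let $M=p^{4D}$. Note that $M$ depends on neither $\eta$ nor $Q$.

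\begin{proposition}\label{prop:complex}
Let $\Gamma\to G$ be a surjection onto a finite group which is injective on every $A_e$. Its kernel is the fundamental group of an $(L,M)$-complex $X$ with cones indexed by $G$, and $\chi(X)\geq|G|$. The cones indexed by $g$ and $g'$ meet exactly at those vertices $z$ of $L$ for which $g^{-1}g'\in A_z$.
\end{proposition}

\begin{proof}
The group $\Gamma$ is the direct limit of the inclusions $A_x\to A_e$ for $x\in e$. View these as a simple complex of groups over the cone on $L$, with trivial group at the apex. Its development is simply connected \cite[II.12.20]{BH}, and the kernel acts freely on it. Let $X$ be the quotient. Thus $\cG$ has vertices $gA_x$ and $gA_e$, with $gA_x$ joined to $gA_e$ for $x\in e$, and each $g\in G$ determines a copy of $L$. The bounds involving $M$ are clear.

Comparing supports gives $A_x\cap A_y=\langle a_e\rangle$ inside $A_e$, for $e=xy$. By (C1), a nonzero combination of the check vectors at $y$ has fewer than $s$ zeros, so distinct generators at $y$ span subgroups with trivial intersection. Hence a path common to two copies of $L$ cannot contain three consecutive vertices of $\Theta$. It therefore has length at most $4$. Finally, $\cG$ has at most $2|\Theta||G|/p$ edges, so $\chi(X)\geq|G|\,(b_1(\Theta)-2|\Theta|/p)\geq|G|$.
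\end{proof}

\section{A residual chain of expanders}\label{sec:chain}

Let $\cS$ be the set of pairs $(e,g)$ with $1\neq g\in A_e$. Let $\mu$ be the image in $\Gamma$ of the uniform measure on $\cS$, and let $T$ be its averaging operator. This section is devoted to the following theorem.

\begin{theorem}\label{thm:chain}
Let $\lambda_0\in(0,1)$. If $Q$ is large enough, then $\Gamma$ has a residual chain $(\Gamma_n)$ such that $\|T\|\leq\lambda_0$ on the functions of mean zero on $\Gamma/\Gamma_n$, for every $n$.
\end{theorem}

The chain will consist of the kernels of the representations \eqref{eq:rho}. We first prove estimates for transcendental solutions, using a valuation, and then specialise to finite fields. Throughout, $\eps>0$ is small and $Q$ is large in terms of $\eps$.

\subsection{Generic solutions}

Let $F$ be a finite extension of $k$. Let $y,y'$ be points of $\cV$ whose coordinates, together with a further variable $t$, are algebraically independent over $F$. Let $E$ be an algebraically closed field containing them. Give $E$ a non-archimedean absolute value which is trivial on $F(y,y')$ and has $|t|>1$. Vectors carry the maximum norm, and a bar denotes reduction to the residue field.

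\begin{lemma}\label{lem:generic}
\begin{enumerate}[(a)]
\item Let $u,u'\in V\otimes E$. For all but a proportion $\eps$ of the pairs $(e,g)\in\cS$,
\[
\|uN_g(ty)+u'N_g(ty')\|=|t|\max(\|u\|,\|u'\|).
\]
\item Let $\fh$ be a nonzero proper subspace of $\fsl_K(E)$. For all but a proportion $\eps$ of the pairs, $\Ad(1+N_g(ty))$ increases the norm of a Pl\"ucker vector of $\fh$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may discard two kinds of sets of edges, since both have proportion $o(1)$ as $Q\to\infty$. The first kind is a set containing no generic $K$-tuple, by (P5). For the second, fix a subfield of the residue field with transcendence degree at most $K^4+1$ over $F$. Consider the edges $e$ for which the coordinates of $(y,y')$ in $\cV_e^2$ are algebraically dependent over it. By (C3), each class contains at most $K^4+1$ of them.

(a) Scale so that the maximum is $1$, and say $\bar u\neq0$. The edges with $\bar u\in W_e$ contain no generic tuple. For the other edges, the linear map $(v,v')\mapsto\bar uN_g(v)+\bar u'N_g(v')$ is nonzero by \eqref{eq:rankone}. It is then nonzero at $(y,y')$, unless $e$ is of the second kind for the field generated by $\bar u$ and $\bar u'$.

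(b) The normaliser $\mathfrak n$ of $\bar\fh$ is a proper Lie subalgebra, since $\fsl_K$ is simple. We claim that the edges $e$ with $N_g(\cV)\subseteq\mathfrak n$ for some $1\neq g\in A_e$ contain no generic tuple $(e_i)$. Otherwise \eqref{eq:rankone} gives a basis $u_i\in W_{e_i}$ with $W_{e_i}^\perp\otimes u_i\subseteq\mathfrak n$. Let $i\neq j$, and take $\phi'\in W_{e_j}^\perp$ with $\phi'(u_i)=1$. For $\phi\in W_{e_i}^\perp\cap u_j^\perp$ we have
\[
[\phi\otimes u_i,\phi'\otimes u_j]=\phi\otimes u_j.
\]
Since $(W_{e_i}^\perp\cap u_j^\perp)+W_{e_j}^\perp=u_j^\perp$, the algebra $\mathfrak n$ contains all off-diagonal matrices. These generate $\fsl_K$, and the claim follows.

Let $\omega$ be a Pl\"ucker vector of $\fh$ whose largest coordinate is $1$. Its image under $\Ad(1+tN_g(y))$ is a polynomial in the coordinates of $y$ in $\cV_e$, with coefficients in $F(t,\omega)$. If $N_g(\cV)\not\subseteq\mathfrak n$, one of its linear coefficients has norm $|t|$. The norm of the image is the largest norm of a coefficient, unless $e$ is of the second kind for the residue field of $F(t,\omega)$.
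\end{proof}

\subsection{The diagonal blocks}

For $v\in\cV\otimes\FF_q$, let $\rho_v\colon\Gamma\to S=\SL_K(\FF_q)$ be given by $g\mapsto1+N_g(v)$.

\begin{proposition}\label{prop:diagonal}
There is $c=c(K,p)\in(0,1/4)$ such that, with $\vartheta=\eps^c$, the following holds. Fix a homomorphism from $\Gamma$ to a finite group $G$, and let $v$ be uniformly random. With probability $1-o(1)$ as $q\to\infty$, we have $\|T\|\leq\vartheta$ in every unitary representation of $G\times S$ without $S$-invariant vectors.
\end{proposition}

\begin{proof}
Put $\lambda=2\sqrt\eps$ and consider the generic representation $\rho=\rho_{ty}$. By Lemmas \ref{lem:generic} and \ref{lem:norm}(b), the nonzero vectors of $V\otimes E$ and the nonzero proper subspaces of $\fsl_K(E)$ form $\Gamma$-sets of norm at most $\lambda$. By Lemma \ref{lem:norm}(a), so does $\rho(\Gamma)$. Hence a sample $\gamma$ from $\mu^{*j}$ preserves any given nonzero proper subspace of $\fsl_K(E)$ with probability at most $\lambda^j$. The same bound holds for the probability that $\rho(\gamma)$ lies in a given finite, and hence in a given locally finite, subgroup.

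Take $J=K^4+1$ independent samples. By Burnside's theorem, each sample enlarges the algebra generated by the previous ones under $\Ad\rho$, with probability at least $1-\lambda^j$, until this is the full matrix algebra. Suppose this has happened after $J-1$ samples, and choose a basis $b_1=1,b_2,\dots$ consisting of words of length at most $J$ in them.

If all the traces $\tr(b_ib_lb_m)$ lie in $\overline\FF_p$, then the $\overline\FF_p$-span of the $b_i$ is an algebra. Its unit group is locally finite, and it contains every $b$ with all $\tr(bb_i)\in\overline\FF_p$. The last sample avoids it with probability at least $1-\lambda^j$. So with probability at least $1-J\lambda^j$ the samples generate the full algebra, and some word of length at most $3J$ in them has nonconstant trace.

The relevant minor and trace are polynomials of degree $O(j)$ in $ty$. Specialise $ty$ to $v$. By the Schwartz--Zippel lemma, with probability $1-O(jq^{-1/2})$ the minor is nonzero and the trace lies in no proper subfield. By Lemma \ref{lem:LP}, the samples then generate $S$. Thus
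\[
\EE_v\max_{H<S}\mu^{*j}(\rho_v^{-1}H)^J\leq J\lambda^j+O(jq^{-1/2}),
\]
where $H$ runs over the proper subgroups. Let $j$ be the least even integer with $\lambda^j\leq q^{-1/2}$. With probability $1-o(1)$ the maximum is at most $q^{-1/(3J)}$. The image of $\mu^{*j/2}$ then gives mass at most $q^{-1/(6J)}$ to each coset of a proper subgroup, and Theorem \ref{thm:BG} applies to it.

Split the image of $\mu^{*jj_0/2}$ in $G\times S$ according to the $G$-coordinate. Each part has squared $\ell^2$-norm at most $q^{1/2}/|S|$. By the Plancherel formula and the bound on dimensions, it has norm at most $2q^{-1/4}$ in each nontrivial irreducible representation of $S$. Hence $\|T\|^{jj_0/2}\leq2|G|q^{-1/4}$, and so $\|T\|\leq\lambda^{1/j_0}+o(1)$.
\end{proof}

\subsection{The tower}

We choose finite fields $k=F_0\subset F_1\subset\cdots$ and solutions $v_n,v_n'\in\cV\otimes F_n$ inductively. Let $G_n$ be the group of all block upper triangular $n\times n$ matrices whose $(i,j)$ block is a $K\times K$ matrix over $F_j$, with diagonal blocks of determinant $1$. Let $G_0$ be trivial. Formula \eqref{eq:rho} gives compatible homomorphisms $\rho_n\colon\Gamma\to G_n$.

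Put $\delta_n=(4-2^{2-n})\sqrt\eps$, so that $\delta_n\leq\vartheta$. Choose integers $R_n$ with $2/R_n^2\leq\delta_{n+1}-\delta_n$, and let $b_n=|G_{n-1}|(|\cS|+1)^{R_n}/\vartheta$.

\begin{lemma}\label{lem:tower}
Suppose the choices before step $n$ have been made and satisfy the conditions below. Let $F_n=\FF_q$, and let $v_n,v_n'$ be uniformly random. Then the following hold with probability $1-o(1)$ as $q\to\infty$.
\begin{enumerate}[(T1)]
\item The coordinates of $v'_n$ are linearly independent over $F_{n-1}$.
\item $\|T\|\leq\vartheta$ in every representation of $G_{n-1}\times S$ without $S$-invariant vectors.
\item Over any extension field of $F_n$, every set of at most $b_n$ nonzero vectors for $\rho_n$ has norm at most $\delta_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(T1) is clear, and (T2) is Proposition \ref{prop:diagonal}. The norm of a set of vectors depends only on the labelled graph it spans, and there are finitely many such graphs on at most $b_n$ vertices. So the pairs $(v_n,v_n')$ violating (T3) form a constructible set over $F_{n-1}$. It suffices to prove (T3) for the generic pair $(ty,ty')$.

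Consider an orbit of nonzero vectors $(u,u_n)$, where $u=(u_1,\dots,u_{n-1})$. Call a step ascending if it increases the norm. If $u=0$, the orbit has norm at most $2\sqrt\eps$ by Lemmas \ref{lem:generic}(a) and \ref{lem:norm}(b). Otherwise we may assume that $\|u\|=1$ on the whole orbit, since $\rho_{n-1}$ has entries in a finite field. The map $(u,u_n)\mapsto\bar u$ is then equivariant. Call a vector \emph{bad} if $\bar u_{n-1}=0$. By the same two lemmas, the vectors which are not bad form a set of norm at most $2\sqrt\eps$.

The reduction $\bar u$ of a bad vector is determined by its first $n-2$ blocks, so it takes at most $|G_{n-2}|$ values. Let $R=R_{n-1}$, and let $\omega(u,u_n)$ be the distance from $\bar u$ to these values in the Schreier graph. The set $\{\omega\leq R\}$ has at most $b_{n-1}$ reductions. So it has norm at most $\delta_{n-1}$, by Lemma \ref{lem:norm}(a) and (T3) for $n-1$.

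Let $\chi_1$ and $\chi_2$ be the cosine and sine of $\frac\pi2\min(1,\omega/R)$. For adjacent vectors $z,z'$ we have $\sum_i\chi_i(z)\chi_i(z')\geq1-2/R^2$. Hence, for $f\geq0$,
\[
\langle Tf,f\rangle\leq\sum_{i=1,2}\langle T\chi_if,\chi_if\rangle+\frac2{R^2}\|f\|^2\leq\Big(\delta_{n-1}+\frac2{R^2}\Big)\|f\|^2\leq\delta_n\|f\|^2.\qedhere
\]
\end{proof}

\subsection{The unipotent part}

Write elements of $G_n$ as matrices $(x,b,h)=\left(\begin{smallmatrix}x&b\\0&h\end{smallmatrix}\right)$, with $x\in G_{n-1}$ and $h\in S$. The elements $(1,b,1)$ form an abelian normal subgroup $B$, with quotient $G_{n-1}\times S$. The point of the next proposition is that its bound does not deteriorate with $n$.

\begin{proposition}\label{prop:unipotent}
There are absolute constants $C',c'>0$ such that, if (T2) and (T3) hold and $q$ is large enough, then $\|T\|\leq C'\vartheta^{c'}$ in every irreducible representation of $G_n$ which is nontrivial on $B$.
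\end{proposition}

\begin{proof}
Fix a nontrivial additive character $\psi$ of $\FF_q$. For a $K\times(n-1)K$ matrix $\xi$, let $\cH_\xi$ be the space of functions on $G_n$ with $f((1,b,1)\,\cdot)=\psi(\tr\xi b)f$. The group acts on it by right translation, and norms are normalised averages. We must bound the norm $\beta(\xi)$ of $T$ on $\cH_\xi$ for $\xi\neq0$.

A function in $\cH_\xi$ is determined by the functions $f_x(h)=f(x,0,h)$. For $u\in S$, the left translate $f^u=f(u\,\cdot)$ lies in $\cH_{u^{-1}\xi}$. Below, $o(1)$ refers to $q\to\infty$.

\emph{Step 1: truncation.} Let $f\in\cH_\xi$ be a unit eigenfunction whose eigenvalue has modulus $\beta=\beta(\xi)$. Then $|f|$ is a function on $G_{n-1}\times S$, and $\beta|f|\leq T|f|$. By (T2), $T|f|$ is within $\vartheta$ of a function $m\geq0$ of $x$ alone, with $\|m\|\leq1$. Truncating $\beta f$ at modulus $m$ gives $\phi\in\cH_\xi$ with $|\phi|\leq1$ and $\|\beta f-m\phi\|\leq\vartheta$. Therefore
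\[
|\langle T(m\phi),m\phi\rangle|\geq\beta':=\beta^3-2\vartheta,
\]
and we may assume that $\beta'>0$.

This inner product has the form $\EE_{x,g}\,m(x)m(xg)\,\EE_ha_{x,g}(h)$, where $g$ has law $\mu$. The weights $m(x)m(xg)$ have mean at most $1$. Put $\phi_u=\phi\overline{\phi^u}$, which lies in $\cH_{\xi-u^{-1}\xi}$. Replacing $\phi$ by $\phi_u$ replaces $a(h)$ by $a(h)\overline{a(uh)}$. So for any subgroup $U\leq S$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:difference}
\EE_{u\in U}\langle T(m\phi_u),m\phi_u\rangle\geq\beta'^2.
\end{equation}

\emph{Step 2: reduction to rank one.} Let $U$ be a root subgroup which does not fix $\xi$. Then $\xi-u^{-1}\xi$ has rank one for $1\neq u\in U$. By \eqref{eq:difference}, $\beta'^2\leq\beta(\xi')+1/q$ for some $\xi'$ of rank one. It therefore suffices to treat $\xi=\xi_0\xi_1$, with $\xi_0$ a nonzero column and $\xi_1$ a nonzero row.

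The stabiliser $S_0\leq S$ of $\xi_0$ acts on $\cH_\xi$ by left translation, and commutes with $T$. So we may take $f$ to be either $S_0$-invariant or orthogonal to the $S_0$-invariant functions.

\emph{Step 3: the orthogonal case.} Let $\phi^0$ be the $S_0$-invariant part of $\phi$, so that $\|m\phi^0\|\leq\vartheta$. Apply \eqref{eq:difference} with $U=S_0$. Now $\phi_u$ is a function on $G_{n-1}\times S$, with mean $\langle\phi_x,\phi_x^u\rangle$ over the fibre at $x$. By (T2) and Schur orthogonality,
\[
\beta'^2\leq\vartheta+\EE_x\,m(x)^2\,\EE_u|\langle\phi_x,\phi^u_x\rangle|^2\leq\vartheta+\|m\phi^0\|^2+\frac2{q-1}\leq2\vartheta+o(1).
\]

\emph{Step 4: the invariant case.} Now $\phi_x$ is a function of $z=h^{-1}\xi_0\in\FF_q^K$, which we extend by $\phi_x(0)=0$. The element $(x',b,h')$ acts on functions of $(x,z)$ by sending $\phi$ to
\[
(x,z)\longmapsto\psi(\xi_1xb\,h'^{-1}z)\,\phi_{xx'}(h'^{-1}z).
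\]
After a Fourier transform in $z$, this becomes the permutation representation for the action $(x,\zeta)\mapsto(xx',\xi_1xb+\zeta h')$. The map $(x,\zeta)\mapsto(\xi_1x,\zeta)$ sends this action equivariantly to the action on nonzero vectors.

Let $\tau=\vartheta^{1/10}$, and write $\phi=\phi^\sharp+\phi^\flat$, where $\phi^\sharp_x$ collects the Fourier coefficients of $\phi_x$ of modulus at least $\tau$. There are at most $|G_{n-1}|/\tau^2\leq b_n$ such coefficients in all. By (T3) and Lemma \ref{lem:norm}(a),
\begin{equation}\label{eq:sharp}
|\langle T(m\phi^\sharp),m\phi^\sharp\rangle|\leq\vartheta.
\end{equation}

For a function $a$ on $\FF_q^K$, let
\[
\square a(z,z',z'')=a(z)\,\overline{a(z+z')}\;\overline{a(z+z'')}\,a(z+z'+z'').
\]
Then $\EE\,\square a=\sum|\hat a|^4\geq|\EE a|^4$. Moreover $\square$ is multiplicative and kills linear phases. By H\"older's inequality, any two functions $\phi',\phi''$ of $(x,z)$ satisfy
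\[
|\langle T(m\phi'),m\phi''\rangle|^4\leq\langle T(m\,\square\phi'),m\,\square\phi''\rangle,
\]
where the right side is computed in the permutation representation on $G_{n-1}\times(\FF_q^K)^3$.

Suppose one of $\phi',\phi''$ is $\phi^\flat$ and the other is $\phi$ or $\phi^\sharp$. These functions are bounded by $2/\tau$. On each fibre the mean of $\square\phi^\flat$ is at most $\tau^2$, and the means of $\square\phi$ and $\square\phi^\sharp$ are at most $1$. The independent triples form a single $S$-orbit, of density $1-o(1)$. So (T2) bounds the right side by $\vartheta(2/\tau)^8+\tau^2+o(1)=O(\vartheta^{1/5})$. Together with \eqref{eq:sharp}, this gives $\beta'=O(\vartheta^{1/20})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Choose $\eps$ so that $\max(\vartheta,C'\vartheta^{c'})\leq\lambda_0$. Build the tower by Lemma \ref{lem:tower}, with each $F_n$ large enough for Proposition \ref{prop:unipotent}. A nontrivial irreducible representation of $G_n$ is nontrivial on $B$, or is covered by (T2), or factors through $G_{n-1}$. By induction, $\|T\|\leq\lambda_0$ in all of them. In particular $\rho_n$ is onto. Let $\Gamma_n$ be its kernel.

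Let $\gamma=g_1\cdots g_m$ with $m=|\gamma|\geq1$. The $(1,m+1)$ block of $\rho_{m+1}(\gamma)$ is
\[
N_{g_1}(v_2')\cdots N_{g_m}(v'_{m+1}).
\]
By (T1), the products of one coordinate from each of $v'_2,\dots,v'_{m+1}$ are linearly independent over $k$. So the block is nonzero by Proposition \ref{prop:faithful}. Hence $\bigcap_n\Gamma_n=1$.
\end{proof}

\section{Rank gradient and cost}\label{sec:main}

We can now prove Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
There are an infinite torsion-free hyperbolic group $\Lambda$ with Property (T) and a residual chain $(\Lambda_n)$ in it such that $\RG(\Lambda,(\Lambda_n))>0$.
\end{theorem}

\begin{proof}
We have fixed $D$, $p$ and $M=p^{4D}$. Theorem \ref{thm:rank} gives $\eta$, and Proposition \ref{prop:planes} then gives $\sigma$, which we may assume is less than $1$. The subdivision $L$ is $(\eta,\sigma/2)$-thin. Let $\theta$ and $g_0>24$ be given by Theorem \ref{thm:rank} for $\sigma/2$, and put $\lambda_0=\delta=\theta/(3M)$. None of these constants depends on $Q$. Choose $Q$ so large that $L$ has girth at least $g_0$ and Theorem \ref{thm:chain} holds.

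For large $n$, every $A_e$ embeds in $G_n=\Gamma/\Gamma_n$. Let $X_n$ be the complex of Proposition \ref{prop:complex}, so that $\pi_1X_n=\Gamma_n$. Let $I\subseteq G_n$ have at most $\delta|G_n|$ elements. Each $A_z$ lies in some $A_e$, where $z$ is $e$ or one of its two ends. So the sum in the definition of expansion is at most
\[
3|\cS|\langle T1_I,1_I\rangle\leq3M|\Theta|(\lambda_0+\delta)|I|=\theta|L||I|.
\]
Thus $X_n$ is $(\theta,\delta)$-expanding. Theorem \ref{thm:rank} gives $[\Gamma:\Gamma_n]\leq C(d(\Gamma_n)+1)$, with $C$ independent of $n$. Since $|G_n|\to\infty$, the group $\Gamma$ is infinite and the chain has positive rank gradient.

Let $\Lambda$ be one of the groups $\pi_1X_n$, and let $(\Lambda_n)$ be the tail of the chain. Then $\Lambda$ is torsion-free and hyperbolic by Theorem \ref{thm:sc}. It has finite index in $\Gamma$, so it has Property (T) by Proposition \ref{prop:T}.
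\end{proof}

\begin{corollary}\label{cor:cost}
The action of $\Lambda$ on $\varprojlim\Lambda/\Lambda_n$ is free and ergodic. Its orbit equivalence relation has Property (T) and cost greater than one. Consequently $\Lambda$ does not have fixed price.
\end{corollary}

\begin{proof}
The group $\Lambda$ acts by translations as a dense subgroup of a compact group, so the action is free and ergodic. The relation inherits Property (T) from $\Lambda$ by \cite{Zi}. Its cost is $1+\RG(\Lambda,(\Lambda_n))$ by \cite{AN}. On the other hand, $\Lambda$ has a free action of cost one by \cite{HP}.
\end{proof}

\section*{Appendix. Random configurations of planes}

Here we prove Proposition \ref{prop:planes}. Let $t=Q^2+Q+1$ and $t'=(Q^\ell-1)/(Q-1)$ be the numbers of projective points in a plane and in $k^\ell$. Put $\pi=t^2/t'$ and $N=\lfloor D/\pi\rfloor$, so that $N\asymp Q^{\ell-5}$. Choose $N$ planes independently and uniformly, and let $\Theta_0$ be their intersection graph. We obtain $\Theta$ from $\Theta_0$ by deleting vertices.

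Given $m$ planes, let $Z$ be the number of points of a further random plane lying in their union. Two distinct points both lie in it with probability at most $(t/t')^2$. Hence
\begin{equation}\tag{A.1}\label{eq:moments}
\EE Z\leq m\pi\leq Dm/N,\qquad\EE Z(Z-1)\leq(\EE Z)^2,\qquad\operatorname{Var}Z\leq\EE Z.
\end{equation}
In particular, two planes meet with probability $(1-o(1))\pi$. So the degrees in $\Theta_0$ are asymptotically Poisson with mean $D$.

\subsection*{A.1. General position}

Fix a forest with $j$ components. The expected number of its copies in $\Theta_0$ is $O(N^j)$. Conditionally on a given copy being present, its components are independent. In each of them the root plane is uniform, and every other plane is uniform among the planes meeting its parent.

A tree with at most $\kappa$ vertices therefore violates the first part of (P3), or (P4), with conditional probability $o(1)$. Likewise, the ends of a path of fixed length at least $2$ are adjacent with conditional probability $o(1)$.

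For the second part of (P3), the space $P_B$ has $O(Q^{4\kappa})$ subspaces of dimension $2$. Each lies in the independent space $P_e$ with probability $O(Q^{-2(\ell-5)})=O(N^{-2})$. The expected number of violations is thus $O(Q^{4\kappa})=o(N)$.

So with probability $1-o(1)$, deleting $o(N)$ vertices leaves a graph $\Theta_1$ which satisfies (P3) and (P4), and whose girth tends to infinity. In $\Theta_1$, distinct edges at a vertex give distinct points. The number of neighbours of a vertex in a given set is therefore at most the corresponding $Z$.

For (P5), consider $K$ disjoint trees with at most $\kappa$ vertices each, with a choice of central edge, checks and vector $g_i$ in each. There are boundedly many such patterns. The configurations of the trees are independent and have $\mathrm{GL}_\ell(k)$-invariant laws, and $U_{g_i}$ depends equivariantly on the $i$th configuration. Their spans meet pairwise in $0$ with probability $1-o(1)$.

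Since $V$ is irreducible, the Schwartz--Zippel lemma shows that a random translate of a nonzero vector lies in a given proper subspace with probability $O(1/Q)$. So with probability $1-o(1)$ we can choose the $u_i$ successively to form a basis. The expected number of failing tuples is $o(N^K)$. Hence (P5) holds in any induced subgraph of $\Theta_1$ with at least $N/2$ vertices and degrees in $[0.9D,1.1D]$.

\subsection*{A.2. Degrees and spectral gap}

We first show that for each $\eps>0$ there is $\tau(\eps)\in(0,1/4)$ such that, for large $D$ and with probability $1-o(1)$,
\begin{equation}\tag{A.2}\label{eq:core}
\text{no subgraph of $\Theta_1$ on at most $\tau(\eps)N$ vertices has minimum degree at least $\eps D$.}
\end{equation}
Suppose such a subgraph has $m$ vertices. By taking a random subset of density $1/10$, we find a set $B$ of its vertices such that $3m/4$ of the others have at least $\eps D/20$ neighbours in $B$. By \eqref{eq:moments} and independence, the probability that such sets exist is at most
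\[
\binom Nm3^m\Big(\frac{800m^2}{\eps^2N^2}\Big)^{3m/4}\leq\Big(C\eps^{-3/2}\sqrt{m/N}\Big)^m,
\]
with $C$ absolute. The sum over $m\leq\tau N$ is $o(1)$ if $\tau$ is small.

Let $\eps=10^{-4}$ and $\tau=\tau(\eps)$. Let $\eps_1=10^{-8}\tau$ and $\tau_1=\tau(\eps_1/4)$. For large $D$, with probability at least $0.9$, at most $\tau_1N/2$ vertices of $\Theta_1$ have degree outside $(1\pm\eps_1/2)D$. Delete them, and then repeatedly delete any vertex with more than $\eps_1D/2$ deleted neighbours. If the second phase deleted $\tau_1N/2$ vertices, the deleted set would span more than $\eps_1D/4$ edges per vertex, contrary to \eqref{eq:core}. The remaining graph $\Theta$ thus has at least $N/2$ vertices, and all its degrees lie in $(1\pm\eps_1)D$.

Fix a set $B$ of indices. By Chebyshev's inequality, a plane outside $B$ has $Z>D|B|/N+\eps_1D/2$ with probability at most $4/(\eps_1^2D)$. For large $D$, the probability that $\eps_1N/4$ planes do so is at most $4^{-N}$. So we may assume that this happens for no $B$.

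Let $\mathbf B=\mathbf A-(D/N)\mathbf J$ on $\Theta$. We obtain $\langle\mathbf B1_B,1_{B'}\rangle\leq\eps_1DN$ for disjoint $B,B'$. Averaging over bipartitions gives the bound $4\eps_1DN$ for arbitrary $B,B'$. The sum of all entries of $\mathbf B$ is at least $-\eps_1DN$, so taking complements gives the lower bound $-9\eps_1DN$. Hence $\|\mathbf By\|_1\leq36\eps_1DN\|y\|_\infty$ for real $y$. Since also $\|\mathbf By\|_\infty\leq3D\|y\|_\infty$, we get
\[
\|\mathbf By\|_2^2\leq108\,\eps_1D^2N\|y\|_\infty^2.
\]

Write a real unit vector as $y=y'+y''$, where $y''$ consists of the entries of modulus greater than $(\tau N)^{-1/2}$. By \eqref{eq:core}, the graph on the support of $y''$ has an orientation with out-degrees at most $\eps D$. Its adjacency matrix therefore has norm at most $3\sqrt\eps D$. Thus
\[
\langle\mathbf By,y\rangle\leq\langle\mathbf Ay'',y''\rangle+2\|\mathbf By'\|_2\leq\big(3\sqrt\eps+21\sqrt{\eps_1/\tau}\big)D\leq s.
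\]
This proves (P1). It also shows that $\mathbf A$ has only one eigenvalue above $s$, so $\Theta$ is connected.

\subsection*{A.3. Thinness}

Suppose $\Theta$ is not $(\eta,\sigma)$-thin. Then it has a connected subgraph with $m\leq2\sigma DN$ vertices and $b_1>\eta m$. Here $m$ is at least the girth. Order the vertices by depth-first search of a spanning tree. At least $j=\lceil\eta m/(2D)\rceil$ of the planes meet their parent in one point and an earlier plane in a different point.

Given the earlier planes, this event has probability at most $m\pi^2$, while meeting the parent has probability at most $\pi$. There are at most $4^m$ ordered trees and $2^m$ choices of the $j$ vertices. So the probability of such a configuration is at most
\[
(8N)^m\pi^{m-1}(m\pi)^j\leq(8D)^m\,m\,(2\sigma D^2)^{j-1}.
\]
If $\sigma$ is small in terms of $\eta$ and $D$, this is at most $2^{-m}$ for all large $m$. Since the girth tends to infinity, (P2) holds with probability $1-o(1)$. All the required properties therefore hold together with positive probability. \qed

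\begin{thebibliography}{CRVW}
\bibitem[Ab]{Ab} M.~Ab\'ert, \emph{On a curious problem and what it lead to}, Proc. ICM 2022, Vol.~5, 3374--3387.
\bibitem[AN]{AN} M.~Ab\'ert and N.~Nikolov, \emph{Rank gradient, cost of groups and the rank versus Heegaard genus problem}, J. Eur. Math. Soc. 14 (2012).
\bibitem[AO]{AO} G.~Arzhantseva and A.~Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes 59 (1996).
\bibitem[BG]{BG} J.~Bourgain and A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\FF_p)$}, Ann. of Math. 167 (2008).
\bibitem[BGGT]{BGGT} E.~Breuillard, B.~Green, R.~Guralnick and T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).
\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011).
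\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CRVW]{CRVW} M.~Capalbo, O.~Reingold, S.~Vadhan and A.~Wigderson, \emph{Randomness conductors and constant-degree lossless expanders}, STOC 2002.
\bibitem[Er]{Er} M.~Ershov, \emph{Golod--Shafarevich groups with property (T) and Kac--Moody groups}, Duke Math. J. 145 (2008).
\bibitem[FMW]{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv:2307.01194.
\bibitem[GJM]{GJM} {\L}.~Grabowski, H.~Jard\'on-S\'anchez and S.~Mellick, \emph{Unimodular random graphs with Property (T) have cost one}, arXiv:2506.19454.
\bibitem[Gr]{Gr} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem[HP]{HP} T.~Hutchcroft and G.~Pete, \emph{Kazhdan groups have cost $1$}, Invent. Math. 221 (2020).
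\bibitem[La]{La} M.~Lackenby, \emph{Expanders, rank and graphs of groups}, Israel J. Math. 146 (2005).
\bibitem[LP]{LP} M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).
\bibitem[LS]{LS} V.~Landazuri and G.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\bibitem[LV]{LV} E.~Lindenstrauss and P.~Varj\'u, \emph{Spectral gap in the group of affine transformations over prime fields}, Ann. Fac. Sci. Toulouse Math. 25 (2016).
\bibitem[MW1]{MW1} J.~McCammond and D.~Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002).
\bibitem[MW2]{MW2} J.~McCammond and D.~Wise, \emph{Coherence, local quasiconvexity, and the perimeter of $2$-complexes}, Geom. Funct. Anal. 15 (2005).
\bibitem[Op]{OAI} OpenAI, \emph{A group without fixed price}, preprint, October 2026, github.com/openai/math.
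\bibitem[Oz]{Oz} N.~Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[PS]{PS} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016).
\bibitem[Sl]{Sl} R.~Slutsky, \emph{A product-neighbourhood criterion for fixed price one}, arXiv:2607.20273.
\bibitem[SS]{SS} M.~Sipser and D.~Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory 42 (1996).
\bibitem[Tak]{Ta} M.~Takahasi, \emph{Note on chain conditions in free groups}, Osaka Math. J. 3 (1951).
\bibitem[Tao]{Tao} T.~Tao, \emph{Expansion in finite simple groups of Lie type}, Grad. Stud. Math. 164, AMS, 2015.
\bibitem[Zi]{Zi} R.~Zimmer, \emph{On the cohomology of ergodic actions of semisimple Lie groups and discrete subgroups}, Amer. J. Math. 103 (1981).
\end{thebibliography}

\end{document}
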